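\documentclass[11pt]{article}
\usepackage{amssymb}
\usepackage{latexsym}
\usepackage{amsmath}

\newenvironment{rmk}{\begin{trivlist}\item[]{\bf Remark:} }{\end{trivlist}}
\newenvironment{prf}{\begin{trivlist}\item[]{\bf Proof:} }{\hfill $\Box$ \end{trivlist}}
\newtheorem{thm}{Theorem}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}

\newcommand{\lie}[1]{\mathfrak{#1}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\grad}{grad}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Real}{Re}
\DeclareMathOperator{\Imag}{Im}
\newcommand{\C}{\mathbf{C}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\Lie}{\mathcal{L}}
\newcommand{\db}{\bar\partial}

\begin{document}
\title{On the quantization of the hyperholomorphic line bundle}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\centerline{{\it Subject classification}: Primary 53C26, 53D50, 14H60}
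\tableofcontents

\section{Introduction}
The subject of this paper is the quantization of a hyperk\"ahler manifold $M^{4n}$ on which a circle acts, fixing the complex structure $I$ and rotating $J$ and $K$. In setting up the correspondence with quaternionic K\"ahler geometry, Haydys \cite{Hay} found on such a manifold a line bundle $L$ whose curvature has type $(1,1)$ for every one of the complex structures. Hitchin \cite{Hit3} described it on the twistor space and interpreted it as the quantum line bundle of the whole twistor family. This raises the question of what the corresponding Hilbert space is. We answer it for a class of manifolds which includes the smooth moduli spaces of Higgs bundles.

Holomorphic sections depend too much on the complex structure to be the answer. On the Higgs bundle moduli space, the sections of $L^k$ for the structure $I$ have finite-dimensional weight spaces under the circle. Their generating function $P_k(t)$ is the subject of the equivariant Verlinde formula \cite{GP}, \cite{HL}, \cite{AGP}. For $-I$ there are no sections at all, and for the remaining structures the manifold is Stein.

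We use instead the space $\HH(L^k)$ of square-integrable harmonic spinors with values in $L^k$, for the hyperk\"ahler metric and the hyperholomorphic connection. For Higgs bundles of any coprime rank and degree, with fixed determinant, and for every $k\ge 1$, we prove the following in Theorems \ref{hodge}, \ref{higgs} and \ref{verlinde}.
\begin{itemize}
\item The elements of $\HH(L^{\pm k})$ are $(0,n)$-forms for all the complex structures at once. So a single Hilbert space is the reduced $L^2$ Dolbeault cohomology of every fibre of the twistor space.
\item The Hodge theorem holds in each weight $m$: the space $\HH(L^{-k})_m$ is isomorphic to the sheaf cohomology group $H^n(M,L^{-k})_m$ for the structure $I$.
\item The character of $\HH(L^k)$ is the equivariant Verlinde function, expanded at $t=\infty$ instead of $t=0$:
$$\sum_m \dim \HH(L^k)_m\,t^m=(-1)^nP_k(t).$$
\end{itemize}
The first two statements survive tensoring with any tensor bundle, or with any bundle associated to the universal bundle at points of the curve. We also show that the coordinate ring of the character variety acts on a dense subspace of the Hilbert space, in one way for each of the Stein complex structures.

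The proof needs no formula for the metric and no bound on its curvature. The line bundle has a one-parameter family of Hermitian metrics whose curvature is a hyperholomorphic form plus $\lambda\omega_1$. An identity of Verbitsky \cite{Ver} removes the cohomology above the middle degree when $\lambda>0$, and below it when $\lambda<0$. We show that the cohomology does not change as $\lambda$ passes through zero, and equals the ordinary cohomology, provided that the Hamiltonian of Haydys' $2$-form grows and the Killing field has bounded derivative. We then establish these two properties on the whole Higgs bundle moduli space, directly from the equations.

Several of the ideas have earlier sources. Weighting the Dolbeault complex by a moment map goes back to Witten \cite{Wit}. Braverman \cite{Br1}, \cite{Br2} used sufficiently rapidly growing weights to define an index and a cohomology for noncompact manifolds. The point here is that the particular weight dictated by hyperk\"ahler geometry lies in the interior of the stable range. Our comparison of weights adapts an argument of H\"ormander \cite{Hor}. Concentration in the middle degree is known for untwisted $L^2$ harmonic forms \cite{Hit2}, and that argument also applies to spinors, but it does not determine the middle group. A different quantization, for manifolds whose symmetry group permutes all the complex structures, is given in \cite{AMR}.

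We do not treat singular moduli spaces, or the dependence of the Hilbert space on the Riemann surface. Nor do we reach the main global problem on the quaternionic K\"ahler side. The compact manifolds of positive scalar curvature are now known to be symmetric \cite{OAI}, \cite{HLW}, and nothing here decides the negative case.

\section{The Hilbert space}
\subsection{The line bundle}\label{line}
Let $M$ be a connected complete hyperk\"ahler manifold of dimension $4n$, with K\"ahler forms $\omega_1=g(I\cdot,\cdot)$, $\omega_2$, $\omega_3$. Let $X$ generate an isometric circle action such that
$$i_X\omega_1=-df,\qquad \Lie_X(\omega_2+i\omega_3)=i(\omega_2+i\omega_3).$$
Thus $f=-\mu$ in the notation of \cite{Hit3}, and $Y=\grad f=-IX$. Holomorphic notions refer to $I$ unless we say otherwise.

A $2$-form is {\it hyperholomorphic} if it has type $(1,1)$ for $I,J$ and $K$, or equivalently if it lies in $\lie{sp}(n)$ at each point. The same word is used for a connection with such a curvature. The result of Haydys (\cite{Hay}; see also \cite[Proposition 1]{Hit3}) is that
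$$F=\omega_1-2i\partial\db f$$
is hyperholomorphic.

Let $W$ be a Hermitian holomorphic vector bundle to which the action lifts, preserving both structures. Let $\nabla$ be its Chern connection and $\Theta$ the curvature. On sections of $W$ we have
$$\Lie_X=\nabla_X+i\rho_W$$
for a Hermitian endomorphism $\rho_W$. A form $s$ with values in $W$ has {\it weight $m$} if $\Lie_Xs=ims$. If the metric is multiplied by $e^{-2\chi(f)}$, the connection changes by $-2\partial\chi(f)$. Since $\partial f(X)=i|X|^2/2$, the effect is
\begin{equation}
i\Theta\mapsto i\Theta+2i\partial\db\chi(f),\qquad \rho_W\mapsto\rho_W+\chi'(f)|X|^2.
\label{change}
\end{equation}

We assume given an equivariant line bundle $L$ with a metric $h_0$ for which $i\Theta=\omega_1$. Invariance of the connection gives $d\rho_L=df$, and we fix the constant in $f$ by $f=\rho_L$. By (\ref{change}) the metric $h=e^{2f}h_0$ has $i\Theta=F$ and $\rho=-\phi$, where
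$$\phi=|X|^2-f.$$
This is the hyperholomorphic line bundle, and $\phi$ is the Hamiltonian of $X$ for the form $F$.

We call the action {\it confining} if
\begin{enumerate}
\item $f$ is proper and bounded below,
\item $\phi\ge\epsilon f-C$ for some constants $\epsilon>0$ and $C$,
\item $\nabla X$ is bounded.
\end{enumerate}
An equivariant Hermitian bundle $V$ with an invariant hyperholomorphic unitary connection will be called {\it tempered} if $\rho_V$ is bounded. Duals, tensor products and Schur functors of tempered bundles are tempered. For a confining action the holomorphic tangent bundle is tempered, because its $\rho$ is a multiple of $\nabla X$. Hence so is the canonical bundle $K_M$.

\subsection{Harmonic spinors}
The holonomy reduction to $Sp(n)$ defines a spinor bundle $S$. For each complex structure in the $2$-sphere we have $S=\bigoplus_q\Lambda^{0,q}$, and Clifford multiplication by the corresponding K\"ahler form is $2i(q-n)$ on $\Lambda^{0,q}$. If the curvature of $W$ has type $(1,1)$ for that structure, then the Dirac operator on $S\otimes W$ is $D=\sqrt2(\db+\db^*)$. We write
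$$Q(s)=\Vert\db s\Vert^2+\Vert\db^*s\Vert^2.$$

We shall use the standard consequences of completeness \cite{AV}. Compactly supported smooth forms are dense, in the graph norm, among the $L^2$ forms with $Q(s)<\infty$. The Hilbert space adjoint of $\db$ is the distributional one. An $L^2$ solution of $D^2s=0$ has each of its homogeneous components annihilated by $\db$ and $\db^*$.

The next result is Verbitsky's \cite{Ver}. We give a proof with spinors.

\begin{prp}\label{vanish}
Suppose that $i\Theta-\lambda\omega_1$ is hyperholomorphic, for a constant $\lambda$. Then $Q(s)\ge2\lambda(q-n)\Vert s\Vert^2$ for every $L^2$ form $s$ of type $(0,q)$ with values in $W$.
\end{prp}
\begin{prf}
We may take $s$ smooth with compact support. In an orthonormal frame $D=\sum e_a\cdot\nabla_a$. Put $D_J=\sum Je_a\cdot\nabla_a$, which is also formally self-adjoint. If $R$ is the curvature of $S\otimes W$, then
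$$D^2=\nabla^*\nabla+\sum_{a<b}e_ae_bR(e_a,e_b),\qquad D_J^2=\nabla^*\nabla+\sum_{a<b}e_ae_bR(Je_a,Je_b).$$
As a $2$-form, $R$ is the sum of a $J$-invariant form and $-i\lambda\omega_1$, and $J$ changes the sign of $\omega_1$. So on $(0,q)$-forms
$$D^2-D_J^2=-2i\lambda\,\omega_1\cdot{}=4\lambda(q-n).$$
Hence $2Q(s)=\Vert Ds\Vert^2\ge4\lambda(q-n)\Vert s\Vert^2$.
\end{prf}

When $W$ is hyperholomorphic we denote by $\HH(W)$ the kernel of $D$ in $L^2(S\otimes W)$. For each of the complex structures it is the sum over $q$ of the reduced $L^2$ Dolbeault cohomology groups.

\begin{prp}\label{all}
If every element of $\HH(W)$ has type $(0,n)$ for $I$, then the same is true for all the complex structures.
\end{prp}
\begin{prf}
The scalar curvature vanishes, so $D^2=\nabla^*\nabla+\Theta\cdot{}$. The forms $\omega_1,\omega_2,\omega_3$ act on $S$ as a parallel Lie algebra $\lie{sp}(1)$ which commutes with $\lie{sp}(n)$. It therefore commutes with $D^2$ and acts on $\HH(W)$. By hypothesis $\omega_1$ acts as zero. Since $\lie{sp}(1)$ is simple, every linear combination of the three forms acts as zero.
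\end{prf}

\subsection{Weighted cohomology}\label{weighted}
Now let the action be confining, let $V$ be tempered, and put $W=V\otimes L^{-k}$ with $k\ge1$. Choose $\tau_0$ with
$$\frac{k}{1+\epsilon}<\tau_0<k,\qquad\hbox{and set}\qquad 2\delta=\tau_0-\frac{k}{1+\epsilon}.$$
A smooth function $\chi$ on $[\min f,\infty)$ is {\it admissible} if $\chi'\ge\tau_0$. It defines the metric $h_Vh_0^{-k}e^{-2\chi(f)}$ on $W$, and $\chi(f)=kf$ gives the hyperholomorphic metric. From (\ref{change}) and the inequality $|X|^2\ge(1+\epsilon)f-C$ we get
\begin{equation}
\rho_W=\rho_V-kf+\chi'(f)|X|^2\ge2\delta|X|^2-C.
\label{rho}
\end{equation}
Here and below $C$ is a positive constant, independent of $\chi$ and of the weight, which may change from line to line.

\begin{prp}\label{basic}
For every admissible $\chi$ and every $L^2$ form $s$ of type $(0,q)$ and weight $m$,
\begin{equation}
\delta\,\Vert\,|X|s\Vert^2\le\delta^{-1}Q(s)+(m+C)\Vert s\Vert^2.
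\label{estimate}
\end{equation}
\end{prp}
\begin{prf}
By density and averaging over the circle we may take $s$ smooth with compact support. Let $\iota$ be contraction with $Y^{0,1}=(Y+iX)/2$. The Levi-Civita connection is torsion-free, so on forms with values in $W$
$$\db\iota+\iota\db=\nabla_{Y^{0,1}}+B_1,\qquad \Lie_X=\nabla_X+i\rho_W+B_2,$$
where $B_1,B_2$ are endomorphisms depending linearly on $\nabla X$, and hence bounded. As $s$ has weight $m$,
$$2(\db\iota+\iota\db)s=\nabla_Ys+(\rho_W-m)s+(2B_1-iB_2)s.$$
Take the real part of the inner product with $s$. The first term on the right gives $-\frac12\int(\dive Y)|s|^2$, and $\dive Y$ is bounded. Since $|\iota s|^2+|\iota^*s|^2=|X|^2|s|^2/2$, the left side gives
$$2\Real\left(\langle\iota s,\db^*s\rangle+\langle\db s,\iota^*s\rangle\right)\le2\Vert\,|X|s\Vert\,Q(s)^{1/2}\le\delta\Vert\,|X|s\Vert^2+\delta^{-1}Q(s).$$
The result now follows from (\ref{rho}).
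\end{prf}

Fix $m$, and let $A(\chi)$ be the complex of forms $s$ of weight $m$ such that $s$ and $\db s$ are in $L^2$ for the metric defined by $\chi$. The function $|X|$ is proper. So (\ref{estimate}), with local ellipticity and Rellich's lemma, shows that a sequence with $Q(s)+\Vert s\Vert^2$ bounded has a subsequence converging in $L^2$. The Laplacian therefore has discrete spectrum in weight $m$. In particular $\db$ has closed range, and the cohomology of $A(\chi)$ is finite-dimensional and represented by harmonic forms.

We write $H^q(M,W)_m$ for the cohomology of the weight $m$ part of the ordinary Dolbeault complex, with no condition at infinity. It is a direct summand of the sheaf cohomology.

\begin{prp}\label{indep}
For every admissible $\chi$ the natural map $H^q(A(\chi))\rightarrow H^q(M,W)_m$ is an isomorphism.
\end{prp}
\begin{prf}
The ordinary cohomology can be calculated from the forms with $s$ and $\db s$ locally in $L^2$. Since $f$ is proper, this complex is in weight $m$ the directed union of the $A(\chi)$. It is therefore enough to show that $A(\chi_0)\subset A(\chi_\infty)$ induces an isomorphism in cohomology whenever $\chi_0,\chi_\infty$ are admissible and $\chi_0'\le\chi_\infty'$.

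For large $j$ choose $\chi_j$ with $\chi_0'\le\chi_j'\le\chi_\infty'$, such that $\chi_j=\chi_\infty$ where $f\le j$ and $\chi_j'=\chi_0'$ where $f\ge j+1$. Then $\chi_j-\chi_0$ is bounded, so $A(\chi_j)=A(\chi_0)$ with an equivalent norm. Multiplication by $e^{-\chi_j}$, for $j\le\infty$, moves all the complexes isometrically into one Hilbert space. The differential becomes $d_j=e^{-\chi_j}\db e^{\chi_j}$, with quadratic form $Q_j$. The inclusion into $A(\chi_\infty)$ becomes multiplication by $b_j=e^{\chi_j-\chi_\infty}\le1$. On the set $f\le j$ we have $b_j=1$ and $d_j=d_\infty$.

We first make the following claim.
\begin{quote}
$(*)$ There is no sequence $u_j$, with $j\rightarrow\infty$, such that $\Vert u_j\Vert=1$, $Q_j(u_j)\rightarrow0$ and $b_ju_j$ is $d_\infty$-exact.
\end{quote}
Indeed (\ref{estimate}) holds uniformly in $j$, and $d_j=d_\infty$ on any compact set for large $j$. So a subsequence of the $u_j$ would converge in $L^2$ to a $d_\infty$-harmonic form $u$ of norm one. But then $b_ju_j\rightarrow u$ as well, whereas exact forms are orthogonal to $u$.

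Suppose that a nonzero class in $H^q(A(\chi_0))$ maps to zero. Its $d_j$-harmonic representatives, scaled to have norm one, contradict $(*)$. So the map is injective.

If it is not surjective, there is a nonzero $d_\infty$-harmonic form $v$ orthogonal to its image. Then $b_jv$ is orthogonal to $\ker d_j$. As $d_j$ has closed range, $b_jv=d_j^*z_j$ for some $d_j$-exact form $z_j$. If $\Vert z_j\Vert\rightarrow\infty$, the forms $z_j/\Vert z_j\Vert$ contradict $(*)$. So a subsequence of the $z_j$ has a weak limit $z$, and testing against compactly supported forms gives $v=d_\infty^*z$. Since $v$ is harmonic this forces $v=0$, a contradiction.
\end{prf}

\subsection{The Hodge theorem}
The hyperholomorphic metric is admissible, and so are its neighbours on both sides. This is what allows us to combine the last two sections.

\begin{thm}\label{hodge}
Let $M^{4n}$ be a complete hyperk\"ahler manifold with a confining circle action and hyperholomorphic line bundle $L$. Let $V$ be tempered and $k\ge1$.
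\begin{enumerate}
\item The Dirac operator with values in $V\otimes L^{\pm k}$ has discrete spectrum in each weight. Every element of $\HH(V\otimes L^{\pm k})$ has type $(0,n)$ for all the complex structures.
\item $H^q(M,V\otimes L^{-k})_m=0$ for $q\ne n$, and taking the Dolbeault class gives an isomorphism
$$\HH(V\otimes L^{-k})_m\cong H^n(M,V\otimes L^{-k})_m.$$
\item $\HH(V\otimes L^k)_m$ is dual to $H^n(M,K_M\otimes V^*\otimes L^{-k})_{-m}$.
\end{enumerate}
\end{thm}
\begin{prf}
Take $W=V\otimes L^{-k}$ and $\chi(f)=\tau f$ with $\tau\ge\tau_0$. By (\ref{change}) the curvature is
$$i\Theta_V-k\omega_1+2i\tau\partial\db f=i\Theta_V-\tau F+(\tau-k)\omega_1.$$
Proposition \ref{vanish} shows that $H^q(A(\chi))=0$ for $q>n$ if $\tau>k$, and for $q<n$ if $\tau<k$. By Proposition \ref{indep} these groups equal $H^q(M,W)_m$ whatever the value of $\tau$, so they vanish for all $q\ne n$. Putting $\tau=k$ gives the second statement.

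The space $\HH(W)$ is the Hilbert sum of its weight spaces, so it consists of $(0,n)$-forms for $I$. Propositions \ref{all} and \ref{basic} now give the first statement for $L^{-k}$.

Finally, the conjugate-linear Hodge star is an isometry from $(0,q)$-forms with values in $V\otimes L^k$ to $(0,2n-q)$-forms with values in $K_M\otimes V^*\otimes L^{-k}$. It intertwines the Laplacians and reverses weights. Since $K_M\otimes V^*$ is tempered, the remaining assertions follow.
\end{prf}

\begin{rmk}
The three conditions of Section \ref{line} pass to any closed connected hyperk\"ahler submanifold which is invariant under the circle. So the theorem applies to these submanifolds too.
\end{rmk}

\section{Examples}
\subsection{The flat case}
Let $M$ be the product of an elliptic curve, with coordinate $z$, and $\C$, with coordinate $w$. The circle rotates $w$, and $f=\phi=|w|^2/2$. Suppose $L$ has degree one on the curve. The holomorphic sections of $L^k$ of weight $j$ are $\vartheta(z)w^j$, where $\vartheta$ is a theta function of level $k$. Their generating function is $k/(1-t)$.

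None of these is square-integrable, because the hyperholomorphic metric on $L^k$ grows like $e^{k|w|^2/2}$. The $L^2$ harmonic spinors are spanned instead by
$$\vartheta(z)\,\bar w^je^{-k|w|^2/2}d\bar w,\qquad j\ge0.$$
These have weight $-j-1$, so the character is $kt^{-1}/(1-t^{-1})=-k/(1-t)$.

\subsection{Eguchi-Hanson space}
For the Eguchi-Hanson metric on $T^*S^2$, with the usual radial coordinate $r\ge a$ and the circle acting on the fibres,
$$f=\frac{r^2-a^2}{4},\qquad |X|^2=\frac{r^4-a^4}{4r^2},\qquad \phi=\frac{a^2}{4}\left(1-\frac{a^2}{r^2}\right).$$
The three conditions hold, except that $\epsilon=0$. Here $L^{-k}$ has nonzero holomorphic sections of every large weight, so the second statement of Theorem \ref{hodge} fails. The growth of $\phi$ cannot therefore be dropped.

\subsection{Higgs bundle moduli spaces}
Let $\Sigma$ be a compact Riemann surface of genus at least two, and $E$ a Hermitian bundle whose rank $r\ge2$ and degree are coprime. Let $A$ be a unitary connection inducing a fixed connection on $\det E$, and $\Phi$ a trace-free $(1,0)$-form with values in $\End E$. We take $M$ to be the space of solutions, modulo unitary gauge transformations, of
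$$\db_A\Phi=0,\qquad F_A^0+[\Phi,\Phi^*]=0,$$
where $F_A^0$ is the trace-free part of the curvature.

We recall the facts we need from \cite{Hit1}, \cite{Nit}, \cite{Simp}. Every solution is a stable Higgs bundle, so its only holomorphic endomorphisms commuting with $\Phi$ are scalars. The $L^2$ metric makes $M$ a connected complete hyperk\"ahler manifold. The action $\Phi\mapsto e^{i\theta}\Phi$ is of our type, and $f=\frac12\Vert\Phi\Vert^2$ is proper. For $L$ we take the determinant line bundle. After scaling the $L^2$ metric, Quillen's metric \cite{Q} multiplied by $e^{-f}$ serves as $h_0$ (compare \cite[Section 3.7]{Hit3}).

The tangent space of $M$ consists of the solutions of the linearization of $\db_A\Phi=0$ which are orthogonal to the complex gauge orbit. The gradient of $f$ is the projection of $(0,\Phi)$ onto this space. Thus
\begin{equation}
Y=(-\db_A\xi,\ \Phi-[\Phi,\xi]),\qquad X=iY,
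\label{Y}
\end{equation}
where $\xi$ is the unique trace-free section of $\End E$ which minimizes the norm of $Y$.

In a local coordinate write $\Phi=P\,dz$. Acting on $\End E$, the equations are
\begin{equation}
\nabla_{\bar z}P=0,\qquad \nabla_{\bar z}\nabla_z-\nabla_z\nabla_{\bar z}=[[P,P^*],\,\cdot\,].
\label{local}
\end{equation}

\begin{prp}\label{growth}
$|X|^2/f\rightarrow2$ as $f\rightarrow\infty$, uniformly on $M$.
\end{prp}
\begin{prf}
From (\ref{Y}) we have $\Vert\Phi-[\Phi,\xi]\Vert^2\le|X|^2\le\Vert\Phi\Vert^2=2f$.

We need a fact about matrices. For each $\eta\in(0,1)$ there is a $\kappa>0$ such that
\begin{equation}
|[P,P^*]|\le\kappa|P|^2\quad\Longrightarrow\quad|P-[P,\xi]|^2\ge(1-\eta)|P|^2\ \hbox{ for all }\xi.
\label{matrix}
\end{equation}
By homogeneity and compactness it is enough to prove the right-hand inequality for $P$ near a normal matrix $P_0$ of norm one. Choose a polynomial $p$ with $p(P_0)=P_0^*$. Since $p(P)$ commutes with $P$, we have $\tr([P,\xi]p(P))=0$. Hence
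$$|P-[P,\xi]|\ge|\tr(Pp(P))|/|p(P)|,$$
and the right side tends to $1$ as $P\rightarrow P_0$. This proves (\ref{matrix}).

Now (\ref{local}) gives $\partial_z\partial_{\bar z}|P|^2=|\nabla_zP|^2+|[P,P^*]|^2$. With a fixed metric on $\Sigma$, and $\Delta=\dive\grad$, the same calculation gives
\begin{equation}
\Delta|\Phi|^2\ge c\,|[\Phi,\Phi^*]|^2-C|\Phi|^2
\label{weitz}
\end{equation}
for positive constants depending only on that metric. Integrating, $\Vert[\Phi,\Phi^*]\Vert\le C\Vert\Phi\Vert$. So the part of $\Sigma$ where the hypothesis of (\ref{matrix}) fails contributes at most $C\kappa^{-1}\Vert\Phi\Vert$ to $\Vert\Phi\Vert^2$. Therefore
$$|X|^2\ge(1-\eta)\left(\Vert\Phi\Vert^2-C\kappa^{-1}\Vert\Phi\Vert\right),$$
and $\eta$ is arbitrary.
\end{prf}

To bound $\nabla X$ we have to bound $\xi$. We use a maximum principle for the partial sums of its eigenvalues. For cyclic Higgs bundles, a maximum principle for systems was applied to the $\C^*$-action in \cite{DL}.

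\begin{lemma}\label{xi}
The section $\xi$ is Hermitian, and its eigenvalues have modulus at most $(r-1)/2$.
\end{lemma}
\begin{prf}
The Euler-Lagrange equation for $\xi$ is $\nabla_z\nabla_{\bar z}\xi=[P^*,[P,\xi]]+[P,P^*]$. By (\ref{local}) it is equivalent to
\begin{equation}
(\nabla_z\nabla_{\bar z}+\nabla_{\bar z}\nabla_z)\xi=[P^*,[P,\xi]]+[P,[P^*,\xi]]+2[P,P^*].
\label{EL}
\end{equation}
This also holds for $\xi^*$, so $\xi^*=\xi$ by uniqueness.

Let $\lambda_1\ge\dots\ge\lambda_r$ be the eigenvalues and put $\sigma_j=\lambda_1+\dots+\lambda_j$, so that $\sigma_0=\sigma_r=0$. Let $c$ be the maximum of $2\sigma_j(x)/j(r-j)$ over $x\in\Sigma$ and $0<j<r$. As $\lambda_1=\sigma_1$ and $\lambda_r=-\sigma_{r-1}$, it suffices to show that $c\le1$.

Suppose that $c>1$ and that it is attained at $(j,x)$. At this point
$$\lambda_j-\lambda_{j+1}=2\sigma_j-\sigma_{j-1}-\sigma_{j+1}\ge c>1.$$
So near $x$ the projection $\pi$ onto the sum of the eigenspaces of $\lambda_1,\dots,\lambda_j$ is smooth, and so is $\sigma_j=\tr(\pi\xi)$. Work in an orthonormal eigenbasis at a point, with indices $a\le j<b$. The matrix $\nabla\pi$ has only $(a,b)$ and $(b,a)$ entries, so $d\sigma_j=\tr(\pi\nabla\xi)$. Differentiating $[\pi,\xi]=0$ gives $(\nabla\xi)_{ab}=(\lambda_a-\lambda_b)(\nabla\pi)_{ab}$. Using (\ref{EL}) we obtain
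\begin{align*}
\partial_z\partial_{\bar z}\sigma_j={}&\sum_{a\le j<b}(\lambda_a-\lambda_b)\left(|(\nabla_z\pi)_{ab}|^2+|(\nabla_{\bar z}\pi)_{ab}|^2\right)\\
&+\sum_{a\le j<b}\left((\lambda_a-\lambda_b+1)|P_{ab}|^2+(\lambda_a-\lambda_b-1)|P_{ba}|^2\right).
\end{align*}
All the coefficients are positive near $x$. So $\sigma_j$ is subharmonic there, and hence constant. The set on which $2\sigma_j=cj(r-j)$ is therefore open and closed, and is the whole of $\Sigma$. Then $\pi$ is defined everywhere, and the formula shows that it is parallel and commutes with $\Phi$. This contradicts stability.
\end{prf}

The space $\mathcal{Z}$ of solutions is a principal bundle over $M$ for the gauge group modulo its centre. The orthogonal complements of the orbits define a connection which is hyperholomorphic, as for any hyperk\"ahler quotient \cite[Section 2.1]{Hit3}. Evaluating gauge transformations at a point $x\in\Sigma$ gives the universal $PU(r)$-bundle at $x$.

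\begin{thm}\label{higgs}
The circle action on the Higgs bundle moduli space is confining, and every vector bundle associated to the universal bundle at a point is tempered. Hence Theorem \ref{hodge} holds for every tensor product $V$ of such bundles and of Schur functors of the tangent bundle.
\end{thm}
\begin{prf}
Proposition \ref{growth} gives $\phi/f\rightarrow1$, which is the second condition.

For the third, fix $p\in\mathcal{Z}$ and the section $\xi$ belonging to it. On the affine space of all pairs $(A',\Phi')$ consider the vector field
$$\tilde X=(0,i\Phi')-i(\db_{A'}\xi,[\Phi',\xi]).$$
This is the generator of the circle action plus a fixed infinitesimal unitary gauge transformation. So it is a Killing field, it is tangent to $\mathcal{Z}$, and it projects to $X$. By (\ref{Y}) it is horizontal at $p$. Its derivative is
$$(\alpha,\psi)\mapsto(-i[\alpha,\xi],\ i\psi-i[\psi,\xi]),$$
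which has operator norm at most $r$ by Lemma \ref{xi}.

On $\mathcal{Z}$, the $1$-form dual to $\tilde X$ differs from the pull-back of the $1$-form dual to $X$ by a form $\beta$ which annihilates horizontal vectors and vanishes at $p$. For horizontal fields $v,w$ we then have $d\beta(v,w)=-\beta([v,w])=0$ at $p$. The exterior derivative of the dual of a Killing field is twice its covariant derivative, so $\nabla X$ has operator norm at most $r$.

Finally, by (\ref{Y}) the vertical part of the generator $(0,i\Phi)$ is the infinitesimal gauge transformation $i\xi$, up to sign. So for a bundle associated to the universal bundle at $x$, the endomorphism $\rho$ is the action of $\pm\xi(x)$. This is bounded by Lemma \ref{xi}.
\end{prf}

\subsection{The Verlinde formula}
The characteristic polynomial of $\Phi$ defines the Hitchin map $H:M\rightarrow B$, where $B$ is a vector space of dimension $n$. It is projective \cite{Nit}, and flat because its fibres have dimension $n$ \cite{Lau}. The ring $R=\C[B]$ is freely generated by functions of positive weights $d_1,\dots,d_n$. Consequently, by relative GAGA and Cartan's Theorem B, the groups $H^q(M,W)_m$ of an equivariant algebraic bundle are the weight spaces of its algebraic cohomology. The series
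$$P_k(t)=\sum_m\dim H^0(M,L^k)_m\,t^m$$
is the one studied in \cite{GP}, \cite{HL} and \cite{AGP}.

\begin{thm}\label{verlinde}
For $k\ge1$ the character of the space of $L^2$ harmonic spinors with values in $L^k$ is the expansion in powers of $t^{-1}$ of a rational function:
$$\sum_m\dim\HH(L^k)_m\,t^m=(-1)^nP_k(t).$$
In particular $\HH(L^k)$ is infinite-dimensional.
\end{thm}
\begin{prf}
The bundle $K_M$ is trivial and $L$ is ample on the fibres of $H$. So $R^qH_*L^k=0$ for $q>0$ by relative Kodaira vanishing. By flatness $H_*L^k$ is then locally free. Its rank is positive, since the general fibre is an abelian variety. Being graded, $N=H^0(M,L^k)$ is therefore a nonzero free $R$-module. If $p_k(t)$ records the weights of a basis, then
$$P_k(t)=p_k(t)\prod_{i=1}^n(1-t^{d_i})^{-1}.$$

Grothendieck duality for $H$ gives an equivariant isomorphism
$$H^n(M,K_M\otimes L^{-k})\cong\Hom_R(N,H^0(B,K_B)).$$
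The module $H^0(B,K_B)$ is free on one generator of weight $\sum d_i$. So the right side has character $p_k(t^{-1})\prod t^{d_i}(1-t^{d_i})^{-1}$. By the third statement of Theorem \ref{hodge}, the character of $\HH(L^k)$ is obtained by replacing $t$ with $t^{-1}$. This gives
$$p_k(t)\prod_{i=1}^n\frac{t^{-d_i}}{1-t^{-d_i}}=(-1)^nP_k(t).$$
\end{prf}

\section{The character variety}
\subsection{Decay}
We have calculated the Hilbert space in the complex structure $I$. To see how the functions which are holomorphic for the other structures act on it, we need to know how fast harmonic spinors decay. Let $M$ still be the Higgs bundle moduli space, so that $f\ge0$, and put $\HH=\HH(L^{\pm k})$.

\begin{prp}\label{decay}
For each $a>0$ there is a constant $C_a$ such that
$$\Vert e^{a\sqrt f}s\Vert\le C_ae^{C_a\sqrt{|m|}}\Vert s\Vert$$
for all $m$ and all $s\in\HH_m$.
\end{prp}
\begin{prf}
Using the Hodge star we may assume that the bundle is $L^{-k}$. Let $C$ be the constant in (\ref{estimate}). Choose $C_1$, independent of $m$, such that $\delta|X|^2/2\ge|m|+C+1$ wherever $f\ge f_m=C_1(|m|+1)$. For $\ell>0$ put
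$$b=\min(\delta(f-f_m)_+,\ell),\qquad u=e^bs.$$
Then $Du=db\cdot u$, so $Q(u)\le\delta^2\Vert\,|X|u\Vert^2/2$. Now (\ref{estimate}) gives
$$\int_M\left(\delta|X|^2/2-|m|-C\right)|u|^2\le0.$$
Hence $\int_{f\ge f_m}|u|^2\le(|m|+C)\Vert s\Vert^2$. Let $\ell\rightarrow\infty$, and use the inequality
$$a\sqrt f\le a\sqrt{f_m}+\delta(f-f_m)_++a^2/4\delta.$$
\end{prf}

\subsection{Toeplitz operators}
Let $\mathcal{A}$ be the algebra of continuous functions $g$ on $M$ with the following property: for each $x$, the function $\theta\mapsto g(e^{i\theta}x)$ extends holomorphically to the strip $|\Imag\theta|<2$, and is bounded there by $C\exp(C\sqrt{f(x)})$ with $C$ depending only on $g$. This algebra is closed under complex conjugation.

For $\zeta\in\C^*$ the connection $\nabla_A+\zeta^{-1}\Phi+\zeta\Phi^*$ is projectively flat. It identifies $M$, in the corresponding complex structure, with the twisted $SL(r,\C)$ character variety of $\Sigma$. The coordinate ring of this variety is generated by traces of holonomies. By (\ref{weitz}) and the mean value inequality, $\sup|\Phi|\le C\Vert\Phi\Vert$, and it follows that these traces lie in $\mathcal{A}$. So do the elements of $R$.

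Let $\mathcal{S}\subset\HH$ be the dense subspace of those $s=\sum s_m$ for which $\sum e^{a\sqrt{|m|}}\Vert s_m\Vert$ is finite for all $a$. Let $\Pi$ be the orthogonal projection onto $\HH$, and put $T_gs=\Pi(gs)$.

\begin{prp}
For $g\in\mathcal{A}$ the operator $T_g$ maps $\mathcal{S}$ to itself, and $T_{\bar g}$ is its formal adjoint. If $g_1,g_2\in\mathcal{A}$ are holomorphic for the same complex structure, then $T_{g_1}T_{g_2}=T_{g_1g_2}$. So each $\zeta\in\C^*$ gives a representation on $\mathcal{S}$ of the coordinate ring of the character variety.
\end{prp}
\begin{prf}
By Cauchy's estimate, the component $g^{(j)}$ of $g$ of weight $j$ is bounded by $Ce^{-|j|}\exp(C\sqrt f)$. Proposition \ref{decay} then gives
$$\Vert g^{(j)}s_m\Vert\le C'e^{-|j|}e^{C'\sqrt{|m|}}\Vert s_m\Vert.$$
This spinor has weight $j+m$, and $\Pi$ preserves weights. Since $\sqrt{|j+m|}\le\sqrt{|j|}+\sqrt{|m|}$, we see that $gs\in L^2$ and $T_gs\in\mathcal{S}$. The statement about the adjoint is immediate.

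Now work in the complex structure for which $g_1,g_2$ are holomorphic, and take $s,s'\in\mathcal{S}$. The $L^2$ form $g_2s$ is $\db$-closed, so $g_2s-T_{g_2}s$ lies in the closure of the image of $\db$. The $L^2$ form $\bar g_1s'$ is annihilated by $\db^*$, so it is orthogonal to that closure. Hence
$$\langle T_{g_1g_2}s,s'\rangle=\langle g_2s,\bar g_1s'\rangle=\langle T_{g_2}s,\bar g_1s'\rangle=\langle T_{g_1}T_{g_2}s,s'\rangle.$$
\end{prf}

\begin{rmk}
For $g\in R$, the isomorphism of Theorem \ref{hodge} turns $T_g$ into multiplication by $g$ on $H^n(M,L^{-k})$. The proof of Theorem \ref{verlinde} then shows that the algebraic sum of the weight spaces of $\HH(L^{-k})$ is a free module over the Hitchin Hamiltonians. Its rank is $p_k(1)$, the dimension of the space of sections of $L^k$ on a general fibre, just as in the flat case.
\end{rmk}

\end{document}
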